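# Optimal generalized sorting in polynomial time, with or without predictions

Claude

*Autonomous unpublished manuscript*

## Abstract

Lu, Ren, Sun and Zhang showed that generalized sorting takes $O(n\log n+w)$ probes, with high probability and in polynomial time, given a prediction with $w$ errors. We remove the term $w$. Our polynomial-time algorithm needs no prediction and makes $O(n\log n)$ probes with high probability. On every graph with $m$ edges it makes $O(n\log(2+m/n))$ probes in expectation, which is optimal in the worst case for every $m\ge4n$. The best previous bounds were $O(n\log^4 n)$ in polynomial time, and $O(n\log n)$ in expectation with no bound on running time. We also give a deterministic polynomial-time algorithm that uses a prediction and makes $O(n+w^2)$ probes.

## 1. Introduction

We are given a simple graph $G=(V,E)$ with $n\ge2$ vertices and $m$ edges. The vertices have a hidden total order $\prec$, and *probing* an edge reveals which endpoint comes first. We are promised that consecutive vertices of $\prec$ are adjacent, and we must find $\prec$. A *prediction* is any orientation of $E$, possibly with cycles. Its number of wrong edges, $w$, is unknown to the algorithm.

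### Previous results

| Source | Probes | Remarks |
|---|---|---|
| Huang, Kannan, Khanna [HKK] | $\tilde O(n^{3/2})$ | randomized |
| Lu, Ren, Sun, Zhang [LRSZ] | $O(n\log n+w)$ | high probability, polynomial time |
| [LRSZ] | $O(n(w+1))$ | deterministic, polynomial time |
| Kuszmaul, Narayanan [KN] | $O(\sqrt{mn}\log n)$ | randomized |
| [KN] | $O(n\log(np))$ | expected, only for $G(n,p)$ with a planted path |
| Behnezhad, Ferrante [BF] | $O((n\log n)^{4/3})$ | high probability, polynomial time |
| Khanna, Putterman, Song [KPS] | $O(n\log^4n)$ | expected |
| Mumey [M] | $O(n\log^4n)$ | polynomial time |
| Daliri, Mackey [DM] | $O(n\log n)$ | expected |

The results of [KPS] and [M] are quoted from [DM]. The theorem of [DM] bounds probes only, and the algorithm described there enumerates exponentially large sets.

### New results

**Theorem 1.** Fix $c>0$. There is a randomized polynomial-time algorithm that uses no prediction and always outputs $\prec$. On every instance it makes

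* $O(n\log(2+m/n))$ probes in expectation, and
* $O(n\log n)$ probes with probability at least $1-n^{-c}$.

**Theorem 2.** There is a deterministic polynomial-time algorithm that, given a prediction with $w$ errors, outputs $\prec$ after at most $2n+5(w+1)^2$ probes.

Two algorithms can be run alternately, one probe at a time, until one of them finishes. So a single polynomial-time algorithm makes
$$O\big(n+\min\{w^2,\ n\log(2+m/n)\}\big)$$
probes in expectation, and $O(n+\min\{w^2,n\log n\})$ probes with high probability.

This improves both theorems of [LRSZ]. Theorem 1 improves [DM] in three ways: it runs in polynomial time, it gives a high-probability bound, and it uses $o(n\log n)$ probes whenever $m=n^{1+o(1)}$. It also extends the random-graph bound of [KN] to all graphs. Lower bounds are in Section 8. We have not optimized the constants in Theorem 1, which are very large.

### Method and credit

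As in [KN, KPS, DM], we first learn a prediction and then repair it with the algorithm of [LRSZ]. From [DM] we take four ideas:

* a *cut*, which isolates most errors in a small edge set;
* splitting vertices into copies of bounded degree;
* random *monitors*;
* scheduling cuts of different strengths.

Using endpoints of sampled errors as landmarks also appears in [DM], where the selection rule is credited to [M].

Our main new tool is the depth-first procedure of Section 3. It replaces the order-fitting and uniform-convergence arguments of [DM] by a direct halving argument. This gives a polynomial-time cut whose guarantee has no factor $\log n$. Section 5 then schedules only $O(\log(2+m/n))$ operations, each costing $O(n)$ probes. Theorem 2 combines the deterministic algorithm of [LRSZ] with a path cover.

**Conventions.** For a set $F$ of oriented edges, $\operatorname{err}(F)$ is its number of wrong edges. The instance is fixed, and all expectations are over the algorithm's coins. Sections 2–5 do not use the promise, and there repeated probes are counted each time.

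## 2. Reducing dense errors

**Lemma 3 (Fit).** Let $F\subseteq E$ and $p\in(0,1]$. In polynomial time and with at most $p|F|$ expected probes, one can orient $F$ with at most $n/p$ expected errors.

*Proof.* Run the following depth-first search from unmarked vertices until all are marked. A call at $v$ marks $v$ and goes through its $F$-neighbours $u$. If $u$ is currently unmarked, then with probability $p$ it probes $uv$, and it recurses on $u$ if the answer is $u\prec v$. Orient each edge away from the endpoint whose call finishes first.

Each edge gets at most one coin toss, which gives the probe bound.

Let $X$ count the tosses made at a vertex $v$ for a neighbour $u\prec v$. Each causes a recursive call with conditional probability $p$, so $p\,\mathbb EX\le n$.

Now suppose $u\prec v$ are $F$-neighbours and $v$ finishes first. When $v$ considered $u$, the vertex $u$ had not finished. Nor was $u$ on the stack, because all ancestors of $v$ come after $v$ in $\prec$. So $u$ was unmarked, and this wrong edge is counted by $X$. ∎

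## 3. The sweep

Let $H$ be a simple bipartite graph whose two sides are called *items* and *pivots*. Each node of $H$ is a copy of a vertex of $G$, and each edge is a copy of an edge of $G$. Nodes are compared through their vertices, so two copies of one vertex are tied.

Every edge is predicted to go from its item to its pivot. Thus the edge between item $a$ and pivot $c$ is wrong if $c\prec a$. Let $N$ be the number of items and $|H|$ the number of edges. Let $e_c$ be the number of wrong edges at pivot $c$, and let $W=\sum_ce_c$.

The sweep outputs a set of *frozen* edges, few of which are wrong. It tests a group of items for errors. If it finds none, it freezes edges at the group. Otherwise it moves to the pivot of a random error. In expectation, at most half of the group's errors have their items before that pivot.

### The procedure

The parameters are integers $R\ge2$ and $s\ge1$, and a probability $q\in(0,1]$. Put $t=Rs$.

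Each item starts *open* at level $0$. It is eventually *closed*, by being either *accepted* or *rejected*. A pivot is *live* if it has at least $2t$ open neighbours. An edge is *live* if its item is open and its pivot is live. The set of live edges only shrinks. Let $\top$ be a dummy pivot that comes after everything. Comparisons with $\top$ are free.

**Sweep.** While an open item exists, choose a set $S$ of $s$ open items (or all of them, if fewer remain) and call Process$(S,\top)$.

**Visit$(b)$.** While $b$ has at least $t$ open neighbours, choose a set $S$ of $s$ of them with equal levels and call Process$(S,b)$.

**Process$(S,b)$.**

1. Raise the level of each item of $S$ by one. If the new level is $R$, call Close$(S,b)$ and return.
2. Perform the following *test* up to twice.
   * Sample each live edge $ac$ with $a\in S$ independently with probability $q$.
   * For each sampled edge, probe $ac$ and $ab$. The edge is a *hit* if $c\prec a\prec b$.
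   * If there is no hit, call Close$(S,b)$ and return.
   * Otherwise choose a uniformly random hit $ac$ and call Visit$(c)$.
3. Reject every item of $S$ that is still open.

**Close$(S,b)$.** Probe $ab$ for every open $a\in S$. Accept $a$ if $a\prec b$, and reject it otherwise. At the accepted items, freeze all edges that were live just before this call.

We call the set $S$ of a Process call a *group*. Its level is that of its items after step 1.

Whenever a group is chosen, all open items have levels in $\{0,\dots,R-1\}$. Since $t=Rs$, Visit can always make its choice. Each item belongs to at most one group of each level $1,\dots,R$. All groups but one have size $s$, so there are at most $RN/s+1$ groups.

Two facts follow directly from the procedure.

* **(A)** When Process$(S,b)$ returns, all items of $S$ are closed.
* **(B)** The pivots of nested Visit calls strictly decrease in $\prec$.

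**Lemma 4.** The sweep has the following properties.

1. The expected number of probes is at most $N+4Rq|H|$.
2. Each pivot has fewer than $2t$ non-frozen edges to accepted items.
3. The expected number of rejected items is at most $N/R+\min\{W,\ 2Rq\sum_ce_c^2\}$.
4. The expected number of wrong frozen edges is at most $(3/4)^{R-1}W+2RN/(sq)$.

*Proof.* **Part 1.** An edge takes part in at most $2R$ tests, and each sample costs two probes. Close makes at most one probe per item in total.

**Part 2.** If $a$ is accepted and $ac$ is not frozen, then $a$ was still open at the first moment when $c$ was not live. At that moment $c$ had fewer than $2t$ open neighbours.

**Part 3.** Consider the call forest formed by the Visit calls and by those Process calls that invoke Visit. Its leaves are Visit calls that are disjoint in time. A Visit starts with at least $2t$ open neighbours and ends with fewer than $t$, so it closes more than $t$ items. Hence the forest has at most $N/t$ leaves, and therefore at most $N/t$ nodes with two or more children. A Process call that reaches step 3 is such a node. So step 3 rejects at most $sN/t=N/R$ items in total.

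An item rejected by Close has a wrong edge to a visited pivot. The number of these items is at most $\sum_{c\text{ visited}}e_c\le W$. A pivot $c$ is visited only if one of its wrong edges is sampled, which has probability at most $2Rqe_c$. This gives the other bound in the minimum.

**Part 4.** If $N<s$, no edge is ever live and nothing is frozen. So assume $N\ge s$. Then there are at most $2(RN/s+1)\le4RN/s$ tests.

At any moment, the *candidates* of a call Process$(S,b)$ are the live edges $ac$ with $a\in S$ and $c\prec a\prec b$. The hits of a test are exactly the sampled candidates. The wrong edges frozen by Close$(S,b)$ are exactly the candidates at that moment.

A test with $M$ candidates has no hit with probability $(1-q)^M$, and $M(1-q)^M\le1/(2q)$. So the Close calls in step 2 freeze at most $2RN/(sq)$ wrong edges in expectation.

It remains to treat the Close calls in step 1. Let $X_S$ be the candidate set of the group $S$ when it is created. Let $Y_j$ be the sum of $|X_S|$ over all groups of level $j$. Then $Y_1\le W$, and step 1 freezes exactly $Y_R$ wrong edges. It suffices to prove
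$$\mathbb EY_{j+1}\le\tfrac34\,\mathbb EY_j\qquad(1\le j<R).\tag{1}$$

Let Process$(S',b')$ have level $j+1$, and let $ac\in X_{S'}$. The item $a$ belongs to one call Process$(S,b)$ of level $j$. By (A), this call is still running when $S'$ is created. It is therefore inside Visit$(c_0)$, for the hit $a_0c_0$ chosen in its first or second test. By (B),
$$a\prec b'\preceq c_0\prec a_0\prec b.$$
The edge $ac$ is live when $S'$ is created, so it was live at all earlier times. Thus $ac$ belongs to $X_S$, it was a candidate in that test, and its item strictly precedes $a_0$. We say that this test *passes on* the edge $ac$.

Let $Z_1$ and $Z_2$ be the numbers of edges passed on by the two tests of $S$. A test that is not performed, or has no hit, passes on nothing. Then $Y_{j+1}$ is the sum of $Z_1+Z_2$ over the groups of level $j$.

Condition on the history before a test and on the test having a hit. By symmetry, the chosen hit is uniform among the candidates. So in expectation at most half of the candidates have their item strictly before $a_0$.

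The first test has $|X_S|$ candidates. By (A), the items of the edges it passes on are closed before the second test. So the second test has at most $|X_S|-Z_1$ candidates. Conditional on the history at the creation of $S$, we get
$$\mathbb E[Z_1+Z_2]\le\mathbb E\Big[Z_1+\frac{|X_S|-Z_1}{2}\Big]=\frac{|X_S|}2+\frac{\mathbb EZ_1}2\le\frac34|X_S|.$$
Apply this to the first, second, … group of level $j$, counting zero for a group that does not exist. Summing proves (1). ∎

## 4. The cut

Two sweeps isolate most errors in a small edge set. The number of probes does not depend on the strength $R$.

**Lemma 5 (Cut).** Let $R,h,d$ be powers of two with
$$R\ge2^{10},\qquad h\ge R^{22},\qquad d\ge R^7h.$$
Let $F\subseteq E$ be a possibly random oriented set with $\mathbb E|F|\le nd$ and $\mathbb E\operatorname{err}(F)\le nh$. With fresh coins and at most $12n$ expected probes, one can partition $F$ into $F'$ and $F''$ such that
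$$\mathbb E|F'|\le25nd/R,\qquad\mathbb E\operatorname{err}(F'')\le5nh/R.$$
The running time is polynomial in $n$ and $\log d$.

*Proof.* Note that $(3/4)^{R-1}\le R^{-12}$. We apply Lemma 4 conditionally on the input of each sweep and then take expectations.

Split the outgoing edges of each vertex into bundles of size $d$, with at most one smaller bundle. Create a *tail node* for each bundle. Create *head nodes* from the incoming edges in the same way. This represents $F$ as a simple bipartite graph of maximum degree at most $d$. Each side has at most $n+|F|/d$ nodes, hence at most $2n$ in expectation. Let $f_v\le d$ be the number of wrong edges at head node $v$.

**First sweep: removing heads with many errors.** Make each tail node a *monitor* independently with probability $R^6/d$. In expectation there are at most $2R^6n/d$ monitors, with at most $R^6n$ edges, of which at most $R^6nh/d$ are wrong.

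Run the sweep on these edges with the order $\prec$ reversed. The items are all head nodes and the pivots are the monitors. Because the order is reversed, the wrong edges of the sweep are exactly the wrong monitor edges. Use
$$s=d/R^8,\qquad t=d/R^7,\qquad q=R^{-7}.$$
The expected number of probes is at most $2n+4n=6n$.

*Flag* a head node if it is rejected or has a non-frozen monitor edge. By parts 2 and 3 of Lemma 4, the expected number of flagged nodes is at most
$$\frac{2n}R+\frac{R^6nh}d+\frac{2d}{R^7}\cdot\frac{2R^6n}d\le\frac{7n}R.\tag{2}$$

An unflagged head $v$ has either no wrong monitor edge or a wrong frozen edge. The first event has probability $(1-R^6/d)^{f_v}$, and $f_v(1-R^6/d)^{f_v}\le d/R^6$. Part 4 of Lemma 4 bounds the number of heads of the second kind. Hence
$$\mathbb E\sum_{v\text{ unflagged}}f_v^2\le\frac{nhd}{R^6}+d^2\Big(R^{-12}\cdot\frac{R^6nh}d+\frac{4R^{16}n}d\Big)\le\frac{6nhd}{R^6}.\tag{3}$$

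**Second sweep.** Run a new sweep, with the original order, on all edges of $F$ at unflagged heads. The items are all tail nodes and the pivots are the unflagged heads. Use
$$s=d/R^2,\qquad t=d/R,\qquad q=R^4/(dh).$$
Let $F''$ be the set frozen by this sweep, and let $F'=F\setminus F''$.

The expected number of probes is at most $2n+4R^5n/h\le6n$. By part 4 of Lemma 4,
$$\mathbb E\operatorname{err}(F'')\le R^{-12}nh+4nh/R\le5nh/R.$$
By part 3 and (3), the expected number of rejected tails is at most
$$\frac{2n}R+\frac{2R^5}{dh}\cdot\frac{6nhd}{R^6}=\frac{14n}R.$$

Each edge of $F'$ has a flagged head, has a rejected tail, or is counted in part 2. Using (2),
$$\mathbb E|F'|\le d\cdot\frac{7n}R+d\cdot\frac{14n}R+\frac{2d}R\cdot2n=\frac{25nd}R.$$

In both sweeps $s\ge R$, so there are at most $N+1$ groups. Each takes polynomial time. ∎

## 5. Learning a prediction

**Proposition 6.** For every graph and every hidden order, a polynomial-time algorithm orients $E$ with $O(n\log(2+m/n))$ expected probes and $O(n\log(2+m/n))$ expected errors.

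*Proof.* Let $\beta=2^{10}$, and let $\ell$ be the least positive integer with $m\le n\beta^\ell$. We move sets of oriented edges between integer points $(i,j)$. Let $F_{ij}$ be the union of the sets that arrive at $(i,j)$. We will maintain
$$\mathbb E|F_{ij}|\le n\beta^i,\qquad\mathbb E\operatorname{err}(F_{ij})\le n\beta^j.\tag{4}$$

Put $\delta(i,j)=\min\{j,i-j\}$. Between two points, $\delta$ changes by at most their $\ell_1$ distance. Lemma 5 permits steps of length proportional to $\delta$. We therefore use a grid that is coarser where $\delta$ is larger, as in a Whitney decomposition.

For each power of two $g$ with $1\le g\le\ell$, let
$$\mathcal P_g=\{(i,j)\in(g\mathbb Z)^2:\ 0\le\delta(i,j)\le204g,\ \ i+j\le2\ell\},$$
and let $\mathcal P=\bigcup_g\mathcal P_g$. In $\mathcal P_g$ there are at most $3\ell/g$ values of $i$, and at most $410$ values of $j$ for each. Summing over $g$ gives $|\mathcal P|=O(\ell)$.

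**The schedule.** Place $E$, oriented arbitrarily, at $(\ell,\ell)\in\mathcal P_1$. This satisfies (4). Handle each point of $\mathcal P$ once, in decreasing order of $i+j$, by the applicable rule.

* **(a) $j\le100$.** Make the orientation of $F_{ij}$ final.
* **(b) $j>100$ and $i-j\le100$.** Reorient $F_{ij}$ by Lemma 3 with $p=\beta^{3-j}$. Send it to $(i+1,j-2)$.
* **(c) $\delta(i,j)>100$.** Let $g$ be the power of two with $100g<\delta(i,j)\le200g$. Apply Lemma 5 with $d=\beta^i$, $h=\beta^j$ and $R=\beta^{4g}$. Let $i^+$ and $j^+$ be the least multiples of $g$ strictly greater than $i$ and $j$. Send $F'$ to $(i^+-3g,\,j^+)$ and $F''$ to $(i^+,\,j^+-3g)$.

Lemma 5 applies in (c) because $j\ge88g$ and $i-j\ge28g$.

**Destinations lie in $\mathcal P$.** Every move strictly decreases $i+j$. In (b), the destination has $0\le\delta\le103$, so it lies in $\mathcal P_1$. In (c), each destination $z'$ is within $\ell_1$ distance $4g$ of its source. Hence
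$$96g<\delta(z')\le204g,\tag{5}$$
and $z'\in\mathcal P_g$.

**Each arriving set is small.** Suppose (4) holds at the source. Then a set $Q$ sent to $(i',j')$ satisfies
$$\mathbb E|Q|\le n\beta^{i'-1},\qquad\mathbb E\operatorname{err}(Q)\le n\beta^{j'-1}.\tag{6}$$
In (b) this follows from Lemma 3. In (c) we have $25/R\le\beta^{-3g}$. So the expected size and error count are at most $n\beta^{i-3g}$ and $n\beta^j$ for $F'$, and at most $n\beta^i$ and $n\beta^{j-3g}$ for $F''$. Now use $i^+\ge i+1$ and $j^+\ge j+1$.

**At most 17 sets arrive at a point $z'$.** Rule (b) contributes at most one. For rule (c), inequality (5) leaves at most two values of $g$. Given $g$ and whether the set is $F'$ or $F''$, the pair $(i^+,j^+)$ is determined.

The source lies in some $\mathcal P_{g'}$ with $204g'>100g$, so $g'\ge g/2$. Its coordinates are therefore multiples of $g/2$. They lie in $[i^+-g,i^+)$ and $[j^+-g,j^+)$, which leaves at most four sources. The total is at most $1+2\cdot2\cdot4=17$.

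Since $17\le\beta$, induction gives (4) everywhere.

Rule (b) costs at most $n\beta^{103}$ expected probes, and rule (c) at most $12n$. Every edge ends at a point of type (a), and each such point contributes at most $n\beta^{100}$ expected errors. Summing over the $O(\ell)$ points completes the proof. ∎

For a high-probability bound, we validate each operation and retry it when necessary. One sample serves for all validations, by the description-length argument of adaptive data analysis [D+].

**Proposition 7.** For each fixed $c$, a polynomial-time algorithm makes $O(n\log n)$ probes and outputs an orientation of $E$ that has $O(n\log n)$ errors with probability at least $1-n^{-c}/2$.

*Proof.* Let $L=\lceil C\log n\rceil\ge4|\mathcal P|$, for a sufficiently large constant $C$. Probe $M=9Ln$ independent uniform edges of $E$. Estimate $\operatorname{err}(Q)$ by $m/M$ times the number of draws that are wrong edges of $Q$. The sample is used only for these estimates.

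Follow the schedule of Proposition 6. At a point of type (b) or (c), an *attempt* runs the operation with fresh coins. It is aborted if it exceeds ten times the stated bound on its expected probes. For an output $Q$ destined for $(i',j')$, put $\theta=10n\beta^{j'-1}\ge n$.

Keep the attempt if it was not aborted and every output has size at most $10n\beta^{i'-1}$ and estimated error at most $2\theta$. Otherwise try again. If the schedule is unfinished after $L$ attempts in total, give up and output any orientation. The number of probes is always $O(Ln)$.

Call an estimate *misleading* if either

* $\operatorname{err}(Q)\le\theta$ and the estimate exceeds $2\theta$, or
* $\operatorname{err}(Q)>4\theta$ and the estimate is at most $2\theta$.

For fixed $Q$ and $\theta\ge n$, Chernoff bounds give this probability at most $e^{-M\theta/(3m)}\le e^{-3L}$.

Fix the coins of all $L$ attempts. The outputs of an attempt then depend only on which earlier attempts were kept. So at most $2^{L+1}$ pairs $(Q,\theta)$ can ever be examined, and this family does not depend on the sample. The probability of any misleading estimate is at most $2^{L+1}e^{-3L}\le e^{-L}$.

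If no estimate is misleading, every kept output satisfies the bounds in (6) within a factor $40$, with actual values in place of expectations. Since $17\cdot40\le\beta$, the bounds in (4) then hold for the actual values at every point reached. A completed schedule thus has $O(n\ell)$ errors.

Call an attempt *good* if its input violates these bounds, or if its probe count and the size and error count of each output are all within ten times their expected bounds. There are at most five such quantities. By Markov's inequality, an attempt is good with conditional probability at least $1/2$.

If no estimate is misleading, every good attempt is kept. Giving up then requires fewer than $|\mathcal P|\le L/4$ good attempts among $L$, which has probability at most $e^{-L/8}$. For large $C$ we have $e^{-L}+e^{-L/8}\le n^{-c}/2$. ∎

## 6. Repair, and the proof of Theorem 1

The next lemma is the algorithm and argument of [LRSZ], with degrees kept in the bound. We include the proof for completeness. From now on, answers are stored and repeated probes are free.

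**Lemma 8.** Given a prediction with $w$ errors, a randomized polynomial-time algorithm always finds $\prec$ with at most $2(n+w+Z)$ probes. Here $Z$ is a sum of independent Bernoulli variables with $\mathbb EZ=O(n\log(2+m/n))$.

*Proof.* Let $T_u$ be the set of predicted in-neighbours of $u$ not yet found wrong. Let $S_u\subseteq T_u$ be the set of correct ones. We grow a set $A$, initially empty, such that the true direction of every predicted in-edge of a vertex in $A$ is known. In particular, all directions in $G[A]$ are known.

A pair $(x,y)$, possibly with $x=y$, is *settled* if $x,y\in A$ and one reaches the other in the true orientation of $G[A]$. Each vertex $u$ independently fixes a uniformly random priority order on the pairs of its predicted in-neighbours.

To *try* a vertex $u\notin A$, repeat the following, deleting wrong in-neighbours from $T_u$ as they are found.

* If $T_u\times T_u$ has an unsettled pair, take the first one, $(x,y)$, and probe $xu$ and $yu$. If both are correct, the try fails.
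* Otherwise $T_u$ is totally ordered by known relations. If it is nonempty, probe the edge from its last vertex to $u$. If $T_u$ was empty or this edge is correct, the try succeeds.

Try the vertices outside $A$ in a fixed order, add the first successful one to $A$, and start again. On success, all predicted in-edges of $u$ are known, by probing or by transitivity.

A try succeeds exactly when all pairs in $S_u\times S_u$ are settled. By the promise, this holds for the $\prec$-first vertex outside $A$. So the algorithm reaches $A=V$ and learns $\prec$. Moreover, the sequence of sets $A$ does not depend on the priorities. Hence neither does the time at which each pair becomes settled.

Each repetition makes at most two probes. It finds a new wrong edge, succeeds, or fails. The first two outcomes occur at most $w+n$ times in total.

If a try of $u$ fails at $(x,y)$, then this pair settles strictly later than every pair of $S_u\times S_u$ before it in priority order. So it is a record of the settling times, under any fixed rule for breaking ties. Failing again at the same pair is free.

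Let $Z$ be the total number of these records over all $u$. In a uniform permutation, the events that position $k$ is a record are independent and have probability $1/k$. By concavity,
$$\mathbb EZ\le\sum_u\big(1+2\ln(1+\deg u)\big)\le n+2n\ln(1+2m/n).\qquad∎$$

**Proof of Theorem 1.** Proposition 6 followed by Lemma 8 makes $O(n\log(2+m/n))$ expected probes. Proposition 7 followed by Lemma 8 makes $O(n\log n)$ probes with probability at least $1-n^{-c}$, by a Chernoff bound for $Z$. Both algorithms are always correct and run in polynomial time. Run them alternately. ∎

## 7. Proof of Theorem 2

Call an edge between consecutive vertices of $\prec$ a *path edge*. Call a vertex *exceptional* if the input prediction is wrong on the edge from its immediate predecessor. There are at most $w$ exceptional vertices.

**A cover by known chains.** Use bipartite matching to find a largest set of predicted arcs in which no two arcs share a tail and no two share a head. The correctly predicted path edges form such a set, so the one found has at least $n-1-w$ arcs.

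Probe its arcs, at most $n$ of them, and delete the wrong ones. At least $n-1-2w$ arcs remain. They are correct, so they contain no cycle. They therefore partition $V$ into $k\le2w+1$ directed paths, which we call *chains*.

**Rounds.** Let $D$ be the prediction with all discovered errors corrected. A round starts with $U=V$ and an empty list, and it ends as soon as a probe shows that an arc of $D$ is wrong. Let $y$ denote the last vertex of the list. Probes involving $y$ are omitted while the list is empty.

The round appends a vertex to the list only when it is the unique source of $D[U]$. Consequently, every source of $D[U]$ after that removal has an arc from $y$. While $U\ne\emptyset$, one of three cases applies.

*Case 1: $D[U]$ has exactly one source $v$.* Probe $yv$. If the arc is correct, move $v$ from $U$ to the end of the list. The list thus stays increasing in $\prec$.

*Case 2: $D[U]$ has no source.* Add an auxiliary arc $u\to v$ for all $u\prec v$ in $U$ that lie on the same chain. Take a shortest directed cycle in the resulting digraph.

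If the cycle contains two vertices $u\prec v$ of one chain, minimality forces $v$ to follow $u$ immediately. So the cycle has at most two vertices from each chain, and at most $2k$ arcs. Probe those that belong to $D$. The auxiliary arcs are true, so one of the probed arcs is wrong and the round ends.

*Case 3: $D[U]$ has distinct sources $v_1,v_2$.* Probe $yv_1$ and $yv_2$. Then, for each $i\in\{1,2\}$ and each chain, probe the edge from $v_i$ to its earliest neighbour in $U$ on that chain, if there is one. This takes at most $2k+2$ probes.

We claim that one of these probes finds a wrong arc. Suppose the arcs from $y$ are correct, and say $v_1\prec v_2$. All listed vertices precede $v_1$. The immediate predecessor $z$ of $v_2$ satisfies $z\succeq v_1$, so $z\in U$. On the chain of $z$, the probed neighbour $z'$ of $v_2$ satisfies $z'\preceq z\prec v_2$. But $D$ contains $v_2\to z'$, since $v_2$ is a source. So this arc is wrong and the round ends.

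If $U$ becomes empty, the list is the sorted order. Every other round corrects an error, so there are at most $w+1$ rounds.

**Counting probes.** Suppose Case 1 confirms $y\prec v$ and $v$ is not exceptional. The immediate predecessor $z$ of $v$ has an arc to $v$ in $D$, so it is already listed. Thus $z\preceq y\prec v$, which forces $z=y$. Hence, in each round, Case 1 confirms at most $w$ edges that are not path edges.

The step that ends a round costs at most $2k+2\le4w+4$ probes. Path edges cost at most $n-1$ probes over all rounds together. The total is at most
$$n+(n-1)+(w+1)(5w+4)\le2n+5(w+1)^2.$$
All steps take polynomial time. ∎

## 8. Optimality and what remains open

The following standard counting argument shows that the expected bound in Theorem 1 is tight. See [KN] for the corresponding bound on random graphs.

Let $4n\le m\le\binom n2$, and put $r=\lfloor m/(2n)\rfloor\ge2$. On $\{1,\dots,n\}$, join two vertices when they differ by less than $2r$. This graph has at most $m$ edges.

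Split the vertices into consecutive blocks of size $r$, with at most one smaller block. Every order obtained by permuting within blocks satisfies the promise. There are at least $(r!)^{\lfloor n/r\rfloor}$ such orders, and each probe has two outcomes. So every always-correct algorithm needs $\Omega(n\log(m/n))$ expected probes on one of them.

Now consider predictions with at most $w$ errors, in the worst case over graphs.

* On the complete graph, an always-correct algorithm must probe all $n-1$ path edges, even if the prediction is perfect. So Theorem 2 is optimal for $w=O(\sqrt n)$.
* On the graph above with $m=w$, any fixed prediction has at most $w$ errors. This gives a lower bound of $\Omega(n\log(w/n))$ for $4n\le w\le\binom n2$. So Theorem 1 is optimal for $w\ge n^{1+\varepsilon}$, for every fixed $\varepsilon>0$.

We do not determine the optimal dependence on $w$ between these two ranges. We also leave open whether Theorem 1 can be made deterministic.

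## References

[BF] S. Behnezhad and S. Ferrante. *Generalized Sorting via Four-Cycles.* arXiv:2611.06745, 2026.

[DM] M. Daliri and L. Mackey. *Optimal Generalized Sorting.* arXiv:2612.06291, 2026.

[D+] C. Dwork, V. Feldman, M. Hardt, T. Pitassi, O. Reingold and A. Roth. *Generalization in Adaptive Data Analysis and Holdout Reuse.* NIPS 2015.

[HKK] Z. Huang, S. Kannan and S. Khanna. *Algorithms for the Generalized Sorting Problem.* FOCS 2011, 738–747.

[KN] W. Kuszmaul and S. Narayanan. *Stochastic and Worst-Case Generalized Sorting Revisited.* FOCS 2021; arXiv:2111.07222.

[KPS] Khanna, Putterman and Song, 2026. Theorem 1.1, as cited in [DM].

[LRSZ] P. Lu, X. Ren, E. Sun and Y. Zhang. *Generalized Sorting with Predictions.* SOSA 2021; arXiv:2011.00172.

[M] Mumey, 2026. Theorem 1 and Lemma 3, as cited in [DM].
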